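\documentclass[12pt,a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{definition}{Definition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}

\newcommand{\Blocks}{\mathcal{B}}
\newcommand{\Fam}{\mathcal{Z}}
\newcommand{\eval}{\mathrm{eval}}
\newcommand{\evala}{\mathrm{eval}_{\mathrm{acyc}}}
\newcommand{\bad}{\mathrm{bad}}
\newcommand{\clip}[1]{\langle #1\rangle}

\title{Deterministic Sink Finding in Unique Sink Orientations Takes
  Stretched-Exponential Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  An orientation of the $n$-cube is a unique sink orientation (USO) if
  each face has exactly one sink. We show that every deterministic
  algorithm needs $2^{\Omega(n^{1/10})}$ vertex evaluations in the
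  worst case to find the sink of a USO, and $2^{\Omega(n^{1/32})}$
  evaluations if the USO is promised to be acyclic. The best published
  lower bound for either problem is $\Omega(n^2/\log n)$~\cite{SS04}.
  Our adversary doubles the number of queries that it survives at an
  additive cost in dimension. It relies on two new notions:
  \emph{schemes}, which describe USOs by fixed point equations and can
  be faded out continuously, and \emph{tame schemes}, whose USOs are
  acyclic.
\end{abstract}

\section{Introduction}

\paragraph{Unique sink orientations.}
Stickney and Watson observed that a P-matrix linear complementarity
problem (PLCP) orients the edges of a cube so that every face has
exactly one sink, and that the sink of the whole cube solves the
problem~\cite{SW78}. Szab\'o and Welzl named these objects unique sink
orientations (USOs) and proposed to study them as black
boxes~\cite{SW01}. An algorithm may \emph{evaluate} any vertex, which
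reveals the directions of the incident edges, and it has to find the
sink with few evaluations. A polynomial-time algorithm would solve
PLCP efficiently, and it would solve linear programming (LP) in
strongly polynomial time~\cite{GS06}. This prospect also motivates
much of the structural theory, such as the work of Bosshard and
G\"artner on pseudo USOs, the minimal non-USOs~\cite{BG17}.

The best published algorithms use $O(1.61^n)$ evaluations in the
deterministic case and an expected $O(1.438^n)$ in the randomized
case~\cite{SW01}. On acyclic USOs, \textsc{RandomFacet} needs an
expected $e^{2\sqrt n}$ evaluations~\cite{G02}, which Hansen and Zwick
have recently improved to $e^{\sqrt{(2+o(1))n}}$~\cite{HZ26}.

Superpolynomial lower bounds have been shown for particular
algorithms, for instance \textsc{RandomEdge}~\cite{MS06} and
\textsc{BottomAntipodal}~\cite{SS05}. For arbitrary algorithms, they
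have been shown in models with less structure: when only the whole
cube must have a unique sink~\cite{A83}, and for deterministic
algorithms on abstract optimization problems~\cite{G95}. For USOs, the
best published bound is due to Schurr and Szab\'o: deterministic
algorithms need $\Omega(n^2/\log n)$ evaluations, even in the acyclic
case~\cite{SS04}. Whether polynomially many evaluations suffice is
listed as a major open problem in~\cite{Z26}.

\paragraph{An adversary that forgets.}
We answer this question in the negative for deterministic algorithms.
They need $2^{\Omega(n^{1/10})}$ evaluations on general USOs, and
$2^{\Omega(n^{1/32})}$ on acyclic ones. The bounds are unconditional,
and the algorithm may jump between vertices and compute without limit.
Hence the black-box model cannot yield a deterministic polynomial-time
algorithm for PLCP or LP.

The outline is as follows. Suppose that an adversary has answered
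$2^j$ queries, and that every queried vertex has many outgoing edges.
Then a shallow decision tree can either certify that a new vertex is
unlike all queried ones, or supply it with almost as many outgoing
edges. In the first case, a fresh adversary takes over the coordinates
that the tree has not inspected, and it survives another $2^j$
queries. The depth of the tree depends only on the logarithm of the
number of queries.

Restarting inside a face is the strategy of Schurr and
Szab\'o~\cite{SS04}, and Matou\v{s}ek and Szab\'o use it to force
\textsc{RandomEdge} to solve a subproblem repeatedly~\cite{MS06}. The
difficulty with a general algorithm is that the old orientation
contains no suitable faces. We have to \emph{erase} it away from the
queried vertices, keep it at these vertices, and maintain unique sinks
in all faces in between. Our main technical contribution is a class of
USOs in which this can be done again and again.

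\paragraph{Overview of the paper.}
Section~\ref{sec:cubes} fixes the notation. Section~\ref{sec:tests}
constructs the decision trees, which we call \emph{tests}.
Section~\ref{sec:schemes} introduces \emph{schemes} and shows that
they define USOs. Section~\ref{sec:doubling} describes the adversary.
The next two sections are needed only for the acyclic case:
Section~\ref{sec:tame} shows that the adversary avoids cycles if its
tests are monotone, and Section~\ref{sec:monotone} provides such
tests. Section~\ref{sec:counting} chooses the parameters and derives
the lower bounds. Section~\ref{sec:conclusion} lists open problems.

\section{Cubes and Targets}\label{sec:cubes}

The vertices of the $n$-cube are the subsets of $[n]=\{1,\ldots,n\}$.
Its edges are the pairs $\{X,X\oplus\{i\}\}$, where $\oplus$ denotes
symmetric difference. The \emph{outmap} $\phi$ of an orientation
assigns to $X$ the set of all $i$ for which this edge leaves $X$. We
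prefer to work with the \emph{target}
\[
T(X):=X\oplus\phi(X).
\]
The edges leaving $X$ are those that lead closer to $T(X)$, and $X$ is
a sink exactly if $T(X)=X$.

\begin{lemma}[{\cite[Lemma 2.3]{SW01}}]\label{lem:sw}
  A map $T:2^{[n]}\to2^{[n]}$ is the target map of a USO if and only
  if $X\oplus X'\not\subseteq T(X)\oplus T(X')$ for all $X\neq X'$.
\end{lemma}

In~\cite{SW01}, the condition is written in the equivalent form
$(\phi(X)\oplus\phi(X'))\cap(X\oplus X')\neq\emptyset$.

An \emph{evaluation}, or \emph{query}, of $X$ returns $T(X)$. Let
$\eval(n)$ be the least number such that some deterministic algorithm
evaluates the sink of every USO of the $n$-cube within that many
queries. Define $\evala(n)$ in the same way for acyclic USOs. An
algorithm that only has to name the sink saves at most one query. Both
functions are nondecreasing, since $X\mapsto T(X\setminus\{n+1\})$
extends a USO by one dimension and creates no cycles.

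For real $x$, we write $x^+:=\max(x,0)$ and $\clip{x}:=\min(x^+,1)$.

\section{Tests and Probes}\label{sec:tests}

A decision tree on a finite set $E$ receives an input $S\subseteq E$
and adaptively \emph{asks} elements whether they belong to $S$.

\begin{definition}[Test]
  Let $\Fam$ be a family of subsets of $E$. A \emph{$z$-test} for
  $\Fam$ is a decision tree that accepts or rejects each
  $S\subseteq E$, such that every accepted $S$ meets all members of
  $\Fam$, and every rejected $S$ satisfies $|E\setminus S|\geq z$. The
  test is \emph{monotone} if supersets of accepted sets are accepted.
\end{definition}

If a $z$-test rejects $S$, then at least $z$ of the \emph{asked}
elements are missing from $S$, because the test still rejects after we
add all other elements to $S$.

We will put the asked elements into the target. This has to be done
gradually, so we need fractional sets.

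\begin{definition}[Mask]
  A \emph{mask} $a$ on $E$ consists of numbers $a_i\in[0,1]$,
  $i\in E$, and a \emph{reserve} $a_*\geq0$. It \emph{flags} the
  elements $i$ with $a_i=1$. The \emph{join} $a\vee b$ has entries
  $\max(a_i,b_i)$ and reserve $a_*+b_*$. The \emph{excess} of $a'$
  over $a$ is
  \[
  e(a,a'):=\Bigl(a'_*-a_*+\sum_{i\in E}(a'_i-a_i)^+\Bigr)^+.
  \]
\end{definition}

Nonzero reserves are used only in the acyclic case. The excess is not
symmetric, but it satisfies
\begin{equation}\label{eq:excess}
\begin{aligned}
e(a,a'')&\leq e(a,a')+e(a',a''),\\
e(a\vee b,a'\vee b')&\leq e(a,a')+e(b,b').
\end{aligned}
\end{equation}
A family of masks $a(u)$ has \emph{speed} $w$ if
$e(a(u),a(u'))\leq w|u-u'|$ for all $u,u'$.

\begin{definition}[Probe]
  A \emph{probe of speed $w$} for a test on $E$ is a family of masks
  $\pi(S,u)$, where $S\subseteq E$ and $u\in[0,1]$, with the following
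  properties.
  \begin{itemize}
  \item[(P1)] $\pi(S,0)=0$, and $\pi(S,1)$ flags all elements that the
    test asks on input $S$.
  \item[(P2)] For each $u$, some decision tree computes $\pi(S,u)$
    from $S$ and asks only elements flagged by $\pi(S,u)$.
  \item[(P3)] For each $S$, the family $\pi(S,\cdot)$ has speed $w$.
  \end{itemize}
  The probe is \emph{monotone} if $e(\pi(S,u),\pi(S',u))=0$ for all
  $u$ and all $S\subseteq S'$.
\end{definition}

The familiar greedy algorithm for hitting sets yields shallow tests.

\begin{lemma}[Greedy tests]\label{lem:greedy}
  Let $k\geq1$ and $z>\zeta\geq1$ be integers, and let $|E|\leq N$.
  Every family of at most $2^k$ subsets of $E$, each of size at least
  $z$, has a $(z-\zeta)$-test of depth at most $z+kN/\zeta$, with a
  probe of speed $z+kN/\zeta$.
\end{lemma}

\begin{proof}
  Call a member of the family \emph{open} as long as no element of $S$
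  has been found in it. We accept when no member is open, and we
  reject after $z-\zeta$ negative answers. Until then, each open
  member has at least $\zeta$ unasked elements, so some unasked
  element lies in at least a $\zeta/N$ fraction of the open members.
  We ask it. After $\lceil kN/\zeta\rceil$ positive answers, at most
  $2^k\exp(-k)<1$ members are open. Hence the depth $d$ is as claimed.

  In $\pi(S,u)$, the $r$-th element asked on input $S$ gets the value
  $\clip{du-r+1}$. All other entries and the reserve are zero. This
  mask is determined by the first $\lfloor du\rfloor$ answers, and it
  flags the corresponding elements. The speed is $d$.
\end{proof}

\section{Schemes}\label{sec:schemes}

We divide the coordinates into \emph{blocks} of $L$ coordinates each.
A scheme produces a mask on every block, and the flagged coordinates
form the target. The scheme may look at the coordinates that it flags.
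About the others, it learns only one number per block, the
\emph{load}, which is roughly the number of elements that the vertex
has in this block. Loads and masks depend on each other, so they are
defined by a fixed point equation.

Fix positive integers $k$ and $w$, and set $\Delta:=32kw$. For the
\emph{levels} $j=0,\ldots,k$, let
\[
R_j:=(2(k-j)+1)\Delta,\qquad D_j:=(7j+1)w,\qquad
C_j:=\Bigl(1-\frac{k-j}{32k}\Bigr)^{-1}.
\]
We will use that
\begin{equation}\label{eq:constants}
1\leq C_j\leq2,\qquad D_j\leq\frac{\Delta}{4}<R_j,\qquad
\frac1{C_j}=\frac1{C_{j+1}}-\frac w\Delta.
\end{equation}

A \emph{$j$-gauge} on a block is a real function $\gamma$ of the masks
on this block such that
\[
\gamma(a')-\gamma(a)\leq C_j\,e(a,a')\quad\text{for all }a,a'.
\]
Every $(j+1)$-gauge is a $j$-gauge. On a set $\Blocks$ of blocks, a
mask or a gauge is a tuple with one component per block. All
operations, inequalities and speeds are understood block by block. For
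$\lambda,\lambda'\in\mathbb{R}^{\Blocks}$, we write
$\lambda\equiv_j\lambda'$ if
$\max(\lambda_B,R_j)=\max(\lambda'_B,R_j)$ for all $B\in\Blocks$.
Note that $\lambda\equiv_{j+1}\lambda'$ implies
$\lambda\equiv_j\lambda'$.

\begin{definition}[Scheme]
  A \emph{scheme of level $j$} on $\Blocks$ assigns a mask
  $\alpha(S,\lambda,t)$ on $\Blocks$ to every
  $S\subseteq\bigcup\Blocks$, every $\lambda\in\mathbb{R}^{\Blocks}$
  and every \emph{time} $t\in[0,1]$, such that the following
  conditions hold.
  \begin{itemize}
  \item[(S1)] If $S'$ agrees with $S$ on the coordinates flagged by
    $\alpha(S,\lambda,t)$, and if $\lambda'\equiv_j\lambda$, then
    $\alpha(S',\lambda',t)=\alpha(S,\lambda,t)$.
  \item[(S2)] For every \emph{position} $p=(S,\gamma,t)$, where
    $\gamma$ is a $j$-gauge, the equation
    \[
    \lambda=\gamma(\alpha(S,\lambda,t))
    \]
    has exactly one solution, the \emph{load} $\lambda(p)$. We set
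    $\alpha(p):=\alpha(S,\lambda(p),t)$ and write $T(p)$ for the set
    of coordinates flagged by $\alpha(p)$.
  \item[(S3)] We have $\alpha(S,\lambda,0)=0$ for all $S,\lambda$. For
    fixed $S$ and $\gamma$, the mask $\alpha(p)$ has speed $D_j$ as a
    function of $t$.
  \end{itemize}
\end{definition}

Requiring a unique fixed point for every choice of local functions, as
in (S2), is an idea that appears in the work of Baumeler and Wolf on
processes without causal order~\cite{BW16}. Condition (S3) says that
the scheme can be faded out without changing the loads by much.

A vertex $X\subseteq\bigcup\Blocks$ defines the gauge
\[
\omega^X_B(a):=a_*+|X\cap B|+\sum_{i\in B\setminus X}a_i,
\qquad B\in\Blocks,
\]
which is a $j$-gauge for every $j$. A flagged coordinate contributes
$1$, whether or not it belongs to $X$. The \emph{position of $X$} is
$p_X:=(X,\omega^X,1)$. We define the load and the target of $X$ by
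$\lambda(X):=\lambda(p_X)$ and $T(X):=T(p_X)$.

\begin{theorem}[Schemes define USOs]\label{thm:uso}
  For every scheme, $X\mapsto T(X)$ is the target map of a USO.
\end{theorem}

\begin{proof}
  Let $T=T(X)$ and $T'=T(X')$, and suppose that
  $X\oplus X'\subseteq T\oplus T'$. Then $X$ and $X'$ agree on
  $T\cap T'$ and outside of $T\cup T'$. Define
  \[
  S:=(X\cap T)\cup(X'\setminus T),\qquad
  W:=(X'\cap T)\cup(X\setminus T).
  \]
  The set $S$ agrees with $X$ on $T$, and $W$ agrees with $X$ outside
  of $T$. By (S1), we get $\alpha(S,\lambda(X),1)=\alpha(p_X)$, and
  $\omega^W$ and $\omega^X$ take the same value on this mask. So the
  position $(S,\omega^W,1)$ has load $\lambda(X)$ and flags exactly
  $T$.

  But $S$ also agrees with $X'$ on $T'$, and $W$ agrees with $X'$
  outside of $T'$. Hence the same position flags exactly $T'$. We
  conclude that $T=T'$ and thus $X=X'$. Now apply Lemma~\ref{lem:sw}.
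\end{proof}

\section{Doubling the Number of Queries}\label{sec:doubling}

Besides $k,w,L$, the adversary depends on positive integers $m$, $h$,
$z_0\geq\cdots\geq z_k$ and $b_0\geq\cdots\geq b_k$.

\begin{definition}[Admissible parameters]
  The parameters are \emph{admissible} if $z_0\leq w$,
  $L\geq100k^2w$, $m\geq b_0+kh$, and the following hold for all
  $j<k$.
  \begin{itemize}
  \item[(i)] On a set of $L$ elements, every family of at most $2^k$
    subsets of size at least $z_j$ has a $z_{j+1}$-test with a probe
    of speed $w$.
  \item[(ii)] On a set of at most $m$ elements, every family of at
    most $2^k$ subsets of size at least $b_j$ has a $b_{j+1}$-test of
    depth at most $h$.
  \end{itemize}
\end{definition}

\begin{definition}[Bad block]
  In a scheme of level $j$, a block $B$ is \emph{heavy} for a vertex
  $X$ if $\lambda_B(X)>R_j$, and \emph{hungry} if
  $|(T(X)\setminus X)\cap B|\geq z_j$. It is \emph{bad} if it is heavy
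  or hungry. The set of bad blocks of $X$ is denoted by $\bad(X)$.
\end{definition}

\begin{lemma}\label{lem:sink}
  The sink has no bad block.
\end{lemma}

\begin{proof}
  If $T(X)=X$, then no block is hungry. Moreover, all elements of $X$
  are flagged, so $\lambda_B(X)=e(0,\alpha_B(p_X))\leq D_j<R_j$ by
  (S3).
\end{proof}

\begin{theorem}[Adversary]\label{thm:adversary}
  Let the parameters be admissible, let $0\leq j\leq k$, and let
  $\Blocks$ be a set of blocks with $b_0+jh\leq|\Blocks|\leq m$. There
  is a strategy for answering $2^j$ queries
  $X\subseteq\bigcup\Blocks$, one at a time, with the following
  guarantee. After the last answer, there exists a scheme of level $j$
  on $\Blocks$ in which every queried vertex has the given answer as
  its target, and has at least $b_j$ bad blocks.
\end{theorem}

The statement also covers fewer queries, since the adversary can add
queries of its own. The proof is by induction on $j$. We first
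construct the scheme for the inductive step and check that it is one.
The strategy then follows at the end of the section.

\paragraph{The ingredients.}
Let $j<k$, and let $\alpha$ be a scheme of level $j$ on $\Blocks$,
where $b_0+(j+1)h\leq|\Blocks|\leq m$. Suppose that we are given a
nonempty set of at most $2^j$ \emph{old} vertices $Y$, each with at
least $b_j$ bad blocks. For old vertices, the notations $T(Y)$,
$\lambda(Y)$ and $\bad(Y)$ always refer to $\alpha$.

For each block $B$, choose a $z_{j+1}$-test $\tau_B$, with a probe
$\pi_B$ of speed $w$, for the family
\[
\{(T(Y)\setminus Y)\cap B:\ Y\text{ old},\ B\text{ hungry for }Y\}.
\]
On the ground set $\Blocks$, choose a $b_{j+1}$-test $\tau$ of depth
at most $h$ for the family $\{\bad(Y):Y\text{ old}\}$. For
$\ell\in\mathbb{R}$ and $v\in[0,1]$, define
\begin{align*}
\rho_B(S,\ell,v)&:=\pi_B\bigl(S\cap B,\ v\,\clip{(R_j-\ell)/\Delta}\bigr),\\
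c_B(S,\ell)&:=
\begin{cases}
\clip{(R_j-\Delta-\ell)/\Delta}&\text{if $\tau_B$ accepts }S\cap B,\\
0&\text{otherwise},
\end{cases}\\
\kappa(S,\lambda)&:=1-\min_{Y\text{ old}}\ \max_{B\in\bad(Y)}c_B(S,\lambda_B).
\end{align*}
We write $\rho(S,\lambda,v)$ for the mask with components
$\rho_B(S,\lambda_B,v)$. For $v=1$, the probe is fully switched on at
loads up to $R_j-\Delta$, and it is switched off from $R_j$ on. The
number $\kappa\in[0,1]$ measures similarity to the old vertices, and
it will tell us how much of $\alpha$ to keep. As a function of
$\lambda$, it is nondecreasing and $(1/\Delta)$-Lipschitz in the
maximum norm.

A block $B$ is \emph{good} for $(S,\lambda)$ if $c_B(S,\lambda_B)=1$.
This means that $\tau_B$ accepts and $\lambda_B\leq R_{j+1}$. We
distinguish three types of pairs $(S,\lambda)$.
\begin{itemize}
\item The pair is \emph{live} if $\tau$ accepts the set of good
  blocks. The blocks that $\tau$ does not ask are then called
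  \emph{free}. Every $\bad(Y)$ contains a good block, so $\kappa=0$.
\item The pair is \emph{protected} if, for some old $Y$, the set $S$
  agrees with $Y$ on $T(Y)$, and $\lambda\equiv_j\lambda(Y)$. Then
  $\alpha(S,\lambda,1)=\alpha(p_Y)$ by (S1). On the heavy blocks of
  $Y$ we have $\lambda_B>R_j$, and on its hungry blocks $\tau_B$
  rejects. So $\kappa=1$, and in particular the pair is not live.
\item All other pairs are \emph{dead}.
\end{itemize}
Finally, for each accepting leaf $\sigma$ of $\tau$, let
$\alpha^\sigma$ be any scheme of level $j$ on the free blocks of this
leaf.

\paragraph{The doubled scheme.}
We divide the time interval $[0,1]$ into four consecutive
\emph{phases}, with lengths proportional to $2w$, $2w$, $D_j+w$ and
$2w$. These numbers sum to $D_{j+1}$. Within each phase, a local time
$u$ runs linearly from $0$ to $1$. In phase~1, we set
$\beta(S,\lambda,t):=\rho(S,\lambda,u)$. In the other phases,
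$\beta(S,\lambda,t)$ is given by the following table. The arguments
$S$ and $\lambda$ are suppressed; in $\alpha^\sigma$, they are
restricted to the free blocks.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|c|c|c}
(S,\lambda)&\text{phase 2}&\text{phase 3}&\text{phase 4}\\ \hline
\text{live, asked blocks}&\rho(1)&\rho(1)&\rho(1)\\
\text{live at $\sigma$, free blocks}&\rho(1-u)&\alpha^\sigma(u)&\alpha^\sigma(1)\\
\text{dead}&\rho(1)&\rho(1)\vee\alpha(\min(u,\kappa))&\rho(1)\vee\alpha(\kappa)\\
\text{protected}&\rho(1)&\rho(1)\vee\alpha(u)&\rho(1-u)\vee\alpha(1)
\end{array}
\]
The definitions agree where two phases meet. At time $1$, protected
pairs see only the old scheme, while live pairs do not see it at all.

We first record how a probe changes a gauge.

\begin{lemma}\label{lem:block}
  Let $\gamma$ be a $(j+1)$-gauge. For all $S$, $v$ and masks $a$, the
  equation
  \[
  \lambda=\gamma(a\vee\rho(S,\lambda,v))
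  \]
  has a unique solution $\gamma[S,v](a)$, determined block by block.
  It has the following properties.
  \begin{itemize}
  \item[(i)] $\gamma[S,v'](a')-\gamma[S,v](a)\leq
    C_j\bigl(e(a,a')+w|v-v'|\bigr)$. In particular, $\gamma[S,v]$ is a
    $j$-gauge.
  \item[(ii)] $\gamma[S,v](a)\equiv_j\gamma(a)$.
  \item[(iii)] If the probes are monotone, $S\subseteq S'$, and
    $\gamma'\leq\gamma$ is another $(j+1)$-gauge, then
    $\gamma'[S',v]\leq\gamma[S,v]$.
  \end{itemize}
\end{lemma}

\begin{proof}
  Consider one block $B$. By (P3),
  \begin{equation}\label{eq:rho}
  e\bigl(\rho_B(S,\ell,v),\rho_B(S,\ell',v')\bigr)\leq
  w|v-v'|+\frac w\Delta|\ell-\ell'|.
  \end{equation}
  By (\ref{eq:excess}), the right-hand side of our equation is
  therefore Lipschitz in $\lambda_B$ with constant
  $C_{j+1}w/\Delta<1$. So there is a unique solution.

  For (i), let $\ell$ and $\ell'$ be the solutions for $(a,v)$ and
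  $(a',v')$. We may assume $\ell'>\ell$. Then
  \[
  \ell'-\ell\leq C_{j+1}\Bigl(e(a,a')+w|v-v'|+\frac w\Delta(\ell'-\ell)\Bigr),
  \]
  and (i) follows from (\ref{eq:constants}). In the situation of
  (iii), inequality (\ref{eq:rho}) remains true with $S'$ in the
  second mask, and $\gamma'\leq\gamma$. If the solution $\ell'$ for
  $(S',\gamma')$ exceeded the solution $\ell$ for $(S,\gamma)$, the
  same estimate with $a=a'$ and $v=v'$ would give a contradiction.

  For (ii), recall that $\rho_B$ vanishes at loads $\ell\geq R_j$.
  Hence such an $\ell$ is the solution if and only if
  $\ell=\gamma_B(a_B)$.
\end{proof}

\begin{lemma}\label{lem:doubled}
  The map $\beta$ is a scheme of level $j+1$.
\end{lemma}

\begin{proof}
  \emph{Condition (S1).} Let $S'$ agree with $S$ on the coordinates
  flagged by $\beta(S,\lambda,t)$, and let
  $\lambda'\equiv_{j+1}\lambda$. Replacing $\lambda$ by $\lambda'$
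  changes none of $\rho$, $c_B$, $\alpha$, $\alpha^\sigma$, and it
  preserves the type. So we may assume $\lambda'=\lambda$. In phase~1,
  the claim follows from (P2).

  For the other phases, we observe: if $S'$ agrees with $S$ on the
  coordinates flagged by $\rho_B(S,\lambda_B,1)$, then
  $c_B(S',\lambda_B)=c_B(S,\lambda_B)$. Indeed, both values vanish if
  $\lambda_B\geq R_j-\Delta$, and otherwise (P1) applies. There are
  three cases.

  If $(S,\lambda)$ is live, the observation applies to all asked
  blocks. So $(S',\lambda)$ is live at the same leaf $\sigma$, and we
  use (P2) and (S1) for $\alpha^\sigma$.

  If $(S,\lambda)$ is protected via $Y$ and we are in phase~4, then
  all of $T(Y)$ is flagged. So $(S',\lambda)$ is protected via $Y$ as
  well, and we use (P2).

  In the remaining case, the observation applies to all blocks. So
  $(S',\lambda)$ is not live and has the same $\kappa$. In phases~2
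  and~3, the formula for dead pairs is also valid for protected pairs,
  and the claim follows from (P2) and (S1) for $\alpha$. In phase~4,
  the pair $(S,\lambda)$ is dead, and we must exclude that
  $(S',\lambda)$ is protected via some $Y$. If it were, then
  $\kappa=1$, and so
  $\alpha(S,\lambda,1)=\alpha(S',\lambda,1)=\alpha(p_Y)$. Then $S$
  would agree with $S'$, and hence with $Y$, on $T(Y)$. This would
  make $(S,\lambda)$ protected, a contradiction.

  For later use, we note what this argument shows in phases~2 to~4:
  \begin{equation}\label{eq:same}
  \begin{gathered}
  \text{if $(S,\lambda)$ is live, then $(S',\lambda')$ is live at the same leaf;}\\
  \text{otherwise, }\kappa(S',\lambda')=\kappa(S,\lambda).
  \end{gathered}
  \end{equation}

  \emph{Condition (S2).} Fix $S$ and a $(j+1)$-gauge $\gamma$. An
  \emph{equilibrium} of a mask-valued function $F$ is a solution of
  $\lambda=\gamma(F(\lambda))$. We call $\lambda$ live, dead or
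  protected if $(S,\lambda)$ is. In phase~1, the only equilibrium of
  $\beta$ is $\gamma[S,u](0)$.

  For the other phases, let $\bar u$ be $0$ in phase~2, $u$ in
  phase~3, and $1$ in phase~4. We extend the formula for dead pairs to
  all $\lambda$:
  \[
  F_{\bar u}(\lambda):=\rho(S,\lambda,1)\vee
  \alpha\bigl(S,\lambda,\min(\bar u,\kappa(S,\lambda))\bigr).
  \]
  Then $\beta=F_{\bar u}$, except at live $\lambda$ and, in phase~4,
  at protected $\lambda$. We proceed in three steps.

  (a) \emph{$F_{\bar u}$ has a unique equilibrium.} Let $\Lambda(s)$
  be the load of the position $(S,\gamma[S,1],s)$ in $\alpha$, and let
  $g(s):=\kappa(S,\Lambda(s))$. By (S3), $\Lambda$ is Lipschitz with
  constant $C_jD_j\leq\Delta/2$. Hence $g:[0,1]\to[0,1]$ is
  $\frac12$-Lipschitz and has a unique fixed point $s^*$. By
  Lemma~\ref{lem:block} and (S2) for $\alpha$, the equilibria of
  $F_{\bar u}$ are exactly the vectors $\Lambda(s)$ with
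  \begin{equation}\label{eq:fixed}
  s=\min(\bar u,g(s)).
  \end{equation}
  The right-hand side is a contraction. Its fixed point is
  $s=\min(\bar u,s^*)$, since $g(s)\geq s$ for $s\leq s^*$.

  (b) \emph{Live equilibria.} Let $\mu:=\gamma[S,1](0)$. At a live
  $\lambda$, both $\beta$ and $F_{\bar u}$ equal $\rho(S,\lambda,1)$
  on the asked blocks. So a live equilibrium of either function agrees
  with $\mu$ on these blocks, and then $\mu$ is live at the same leaf.
  Conversely, if $\mu$ is live, then $\kappa(S,\mu)=0$, so $\mu$ is
  the equilibrium of $F_{\bar u}$ for every $\bar u$.

  (c) \emph{Protected equilibria in phase~4.} Let $\lambda$ be a
  protected equilibrium of $\rho(S,\cdot,v)\vee\alpha(S,\cdot,1)$, and
  let $a:=\alpha(S,\lambda,1)$. For any $v'$, the vector
  $\lambda':=\gamma[S,v'](a)$ satisfies $\lambda'\equiv_j\lambda$ by
  Lemma~\ref{lem:block}~(ii). So $\alpha(S,\lambda',1)=a$, and
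  $\lambda'$ is a protected equilibrium for $v'$. We apply this in
  both directions between the values $1$ and $1-u$. It follows that
  $\beta$ has a protected equilibrium in phase~4 if and only if the
  equilibrium $\lambda^\circ$ of $F_1$ is protected. In this case, it
  has exactly one, namely
  $\gamma[S,1-u](\alpha(S,\lambda^\circ,1))$.

  Now suppose that $\mu$ is live at the leaf $\sigma$. By (a), (b) and
  (c), all equilibria of $\beta$ are live at $\sigma$. There is
  exactly one. It equals $\mu$ on the asked blocks. On the free
  blocks, it equals $\gamma[S,1-u](0)$ in phase~2, and the load of
  $\alpha^\sigma$ at time $\bar u$ afterwards.

  If $\mu$ is not live, then neither $\beta$ nor $F_{\bar u}$ has a
  live equilibrium. So the equilibrium of $F_{\bar u}$ is the only one
  of $\beta$, unless we are in phase~4 and $\lambda^\circ$ is
  protected. In that case there is no dead equilibrium, and (c) gives
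  the unique one.

  \emph{Condition (S3).} Clearly $\beta$ vanishes at time $0$. Neither
  $\mu$ nor $\lambda^\circ$ depends on the time, so the same case of
  the above description applies throughout a phase. In phases~1, 2
  and~4, the mask on a block is constant, or it has the form
  $a\vee\rho(S,\gamma[S,v](a),v)$ with $a$ fixed and $v=u$ or $v=1-u$.
  By (\ref{eq:rho}) and Lemma~\ref{lem:block}~(i), its speed in $u$ is
  at most $w+(w/\Delta)C_jw\leq2w$.

  In phase~3, the speed is $D_j$ if $\mu$ is live. Otherwise, the mask
  is the join of $\rho(S,\Lambda(s),1)$ and the mask of $\alpha$ at
  the position $(S,\gamma[S,1],s)$, where $s=\min(u,s^*)$. Its speed
  is at most $(w/\Delta)(\Delta/2)+D_j\leq D_j+w$. By the choice of
  the phase lengths, the speed in $t$ is $D_{j+1}$.
\end{proof}

We are ready to describe the strategy.

\begin{proof}[Proof of Theorem~\ref{thm:adversary}]
  Let $j=0$, and let $X$ be the only query. In each block $B$ with
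  $|X\cap B|\leq R_0$, choose $z_0$ elements outside of $X$. This is
  possible because $R_0\leq96k^2w\leq L-z_0$. The answer is the set of
  all chosen elements, and $\alpha(S,\lambda,t)$ is $t$ times its
  indicator vector, with zero reserves. This is a scheme of level $0$,
  as $z_0\leq D_0$. Every block is hungry or heavy for $X$.

  For the step from $j$ to $j+1$, we answer the first $2^j$ queries by
  the strategy of level $j$ on $\Blocks$. This yields the scheme
  $\alpha$ and the old vertices, and we choose tests and probes as
  above. Each accepting leaf $\sigma$ of $\tau$ has at least $b_0+jh$
  free blocks. On these, we start a separate copy of the strategy of
  level $j$.

  For each of the next $2^j$ queries $X$, we compute
  $\mu=\omega^X[X,1](0)$. If $(X,\mu)$ is live at $\sigma$, we pass
  the part of $X$ in the free blocks to the copy for $\sigma$. We
  return its answer, together with the coordinates that
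  $\rho(X,\mu,1)$ flags in the asked blocks. If $(X,\mu)$ is not live,
  then the target of $X$ in $\beta$ does not depend on the schemes
  $\alpha^\sigma$, and we return this target. In the end, each copy
  has received at most $2^j$ queries and provides a scheme
  $\alpha^\sigma$. These complete the definition of $\beta$.

  By the description of the loads in the proof of
  Lemma~\ref{lem:doubled}, the last $2^j$ answers are the targets in
  $\beta$. So are the first $2^j$ answers: for old $Y$, the pair
  $(Y,\lambda(Y))$ is protected, and
  $\beta(Y,\lambda(Y),1)=\alpha(p_Y)$. Hence $Y$ keeps its load and
  its target.

  It remains to count the bad blocks of a query $X$ with load
  $\lambda$ in $\beta$. Recall that $R_{j+1}\leq R_j$,
  $z_{j+1}\leq z_j$ and $b_{j+1}\leq b_j$. If $(X,\lambda)$ is live at
  $\sigma$, then $X$ inherits $b_j$ bad blocks from $\alpha^\sigma$.
  If it is protected via $Y$, then $T(X)\setminus X=T(Y)\setminus Y$
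  and $\lambda\equiv_j\lambda(Y)$, so $X$ inherits the bad blocks of
  $Y$.

  If $(X,\lambda)$ is dead, then $\tau$ rejects, so at least $b_{j+1}$
  blocks are not good. Let $B$ be one of them. If $\lambda_B>R_{j+1}$,
  then $B$ is heavy. Otherwise, $\tau_B$ rejects $X\cap B$, and
  $\rho_B(X,\lambda_B,1)=\pi_B(X\cap B,1)$ flags all asked elements.
  At least $z_{j+1}$ of them are missing from $X$, so $B$ is hungry.
\end{proof}

\section{Tame Schemes}\label{sec:tame}

Acyclicity alone is too weak an induction hypothesis, since a directed
path in the USO of $\beta$ sees $\alpha$ with varying gauges and at
varying times. We therefore consider walks on all positions.

\begin{definition}[Tame scheme]
  In a scheme of level $j$, a step from a position $p=(S,\gamma,t)$ to
  a position $p'=(S',\gamma',t')$ is
  \begin{itemize}
  \item a \emph{slide} if $S'=S$ and $\gamma'=\gamma$;
  \item an \emph{improvement} if $t'=t$, $S'\supseteq S$ and
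    $\gamma'\leq\gamma$;
  \item \emph{neutral} if $t'=t$, $S'$ agrees with $S$ on $T(p)$, and
    $\lambda(p')\equiv_j\lambda(p)$.
  \end{itemize}
  A \emph{closed walk} is a finite cyclic sequence of such steps. The
  scheme is \emph{tame} if every closed walk has the following
  properties.
  \begin{itemize}
  \item[(T1)] No improvement made at the smallest time occurring in
    the walk increases the load of any block.
  \item[(T2)] If the time is constant along the walk, then so is the
    mask.
  \end{itemize}
\end{definition}

\begin{lemma}\label{lem:acyclic}
  The USO of a tame scheme is acyclic.
\end{lemma}

\begin{proof}
  Consider a directed edge $X\to X'$. If $X'=X\cup\{i\}$, then $i$ is
  flagged, and we get from $p_X$ to $p_{X'}$ via $(X,\omega^{X'},1)$.
  If $X'=X\setminus\{i\}$, then $i$ is not flagged, and we go via
  $(X',\omega^X,1)$. In both cases, the intermediate position has load
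  $\lambda(X)$. So the first step is neutral, and the second is an
  improvement.

  A directed cycle therefore yields a closed walk at time $1$. By
  (T2), all vertices of the cycle have the same target. This is
  impossible, because every edge leads closer to it.
\end{proof}

\begin{theorem}[Tame adversary]\label{thm:tame}
  If all tests and probes used by the adversary are monotone, then the
  schemes in Theorem~\ref{thm:adversary} are tame.
\end{theorem}

We will use a simple fact twice. Suppose that a decision tree is run
on a cyclic sequence of inputs, and that every element that is asked
and present in one input is present in the next one. Then all inputs
reach the same leaf. Indeed, the element at the root never disappears,
so it is in all inputs or in none, and we continue in the
corresponding subtree. We call this the \emph{leaf principle}.

\begin{lemma}\label{lem:plain}
  Let the probes be monotone. Consider a closed walk of the doubled
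  scheme $\beta$ with smallest time $t_0$, and a block $B$. Suppose
  that there are fixed $a$ and $v$ such that the mask on $B$ is
  $a\vee\rho_B(S,\lambda_B(p),v)$ at all positions $p=(S,\gamma,t_0)$
  of the walk. Then (T1) and (T2) hold on $B$.
\end{lemma}

\begin{proof}
  At time $t_0$, the load of $B$ is $\gamma[S,v]_B(a)$, so (T1)
  follows from Lemma~\ref{lem:block}~(iii). If the time is constant,
  then $\max(\lambda_B,R_{j+1})$ never increases along the walk and is
  therefore constant. Hence $\pi_B$ is always evaluated with the same
  second argument. No step removes a flagged element from $S$, so (T2)
  follows from (P2) and the leaf principle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tame}]
  At level $0$, the mask depends only on the time, so the scheme is
  tame. We assume that $\alpha$ and all $\alpha^\sigma$ are tame and
  show that $\beta$ is tame, using the notation from the proof of
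  Lemma~\ref{lem:doubled}. Consider a closed walk with smallest time
  $t_0$. If $t_0$ is in phase~1, Lemma~\ref{lem:plain} applies to all
  blocks. So let all times be in phases~2 to~4.

  Call a position $p=(S,\gamma,t)$ live or protected if
  $(S,\lambda(p))$ is. We have seen that $p$ is live at a leaf exactly
  if $(S,\mu)$ is live at this leaf, where $\mu=\gamma[S,1](0)$.

  \emph{Case 1: some position is live.} A slide does not change
  $(S,\mu)$. A neutral step from a live position preserves the leaf,
  by (\ref{eq:same}). An improvement does not increase $\mu$, by
  Lemma~\ref{lem:block}~(iii). As the tests $\tau_B$ are monotone, it
  can only enlarge the set of blocks that are good for $(S,\mu)$.
  Since $\tau$ is monotone, all positions of the walk are live. By the
  leaf principle, they all have the same leaf $\sigma$.

  Lemma~\ref{lem:plain} applies to the asked blocks, and also to the
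  free blocks if $t_0$ is in phase~2. Otherwise, we restrict all
  positions to the free blocks and replace each time by $\bar u$. This
  gives a closed walk of $\alpha^\sigma$ with the same loads, masks
  and kinds of steps, in which $t_0$ becomes the smallest time. So
  (T1) and (T2) follow from the tameness of $\alpha^\sigma$.

  \emph{Case 2: no position is live.} If $t_0$ is in phase~2, we use
  Lemma~\ref{lem:plain} again. So let all times be in phases~3 and~4.
  The \emph{shadow} of $p=(S,\gamma,t)$ is the following position of
  $\alpha$:
  \[
  \hat p:=(S,\gamma[S,1],s(p)),\qquad s(p):=\min(\bar u,s^*).
  \]
  Steps (a) and (c) in the proof of Lemma~\ref{lem:doubled} show that
  \begin{equation}\label{eq:shadow}
  \begin{gathered}
  \beta(p)=\alpha(\hat p)\vee\rho(S,\lambda(p),v),\\
  \lambda(p)\equiv_j\lambda(\hat p),\qquad
  s(p)=\min(\bar u,\kappa(S,\lambda(p))).
  \end{gathered}
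  \end{equation}
  Here, $v=1-u$ if $p$ is a protected position in phase~4. For all
  other positions, $v=1$ and $\lambda(p)=\lambda(\hat p)$.

  The shadows lie on a closed walk of $\alpha$. Indeed, slides become
  slides. Neutral steps become neutral steps, by (\ref{eq:same}) and
  (\ref{eq:shadow}). An improvement from $p$ to $p'=(S',\gamma',t)$
  becomes an improvement from $\hat p$ to
  \[
  p^\dagger:=(S',\gamma'[S',1],s(p)),
  \]
  by Lemma~\ref{lem:block}~(iii), followed by a slide to the shadow
  $\hat p'$ of $p'$. The smallest time of this shadow walk is
  $s_0:=\min_p s(p)$.

  \emph{Claim 1: an improvement from $p$ to $p'$ with $s(p)=s_0$
    satisfies $s(p')=s_0$ and $\lambda(\hat p')\leq\lambda(\hat p)$.}
  By (T1) for $\alpha$, we have
  $\lambda(p^\dagger)\leq\lambda(\hat p)$. The function $\kappa$ is
  nondecreasing in $\lambda$, and it is nonincreasing in $S$ because
  the tests are monotone. So the functions $g$ and $g'$ that belong to
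  $p$ and $p'$ satisfy $g'(s_0)\leq g(s_0)$. By (\ref{eq:fixed}),
  \[
  \min(\bar u,g'(s_0))\leq\min(\bar u,g(s_0))=s_0.
  \]
  The fixed point $s(p')$ of the contraction $\min(\bar u,g'(\cdot))$
  is therefore at most $s_0$. By minimality, it equals $s_0$. Hence
  $\hat p'=p^\dagger$, and Claim~1 follows.

  \emph{Claim 2: every position at which $\bar u$ takes its smallest
    value $\bar u_0$ satisfies $s(p)=s_0$.} For such a position,
  $s_0\leq s(p)\leq\bar u_0$, so we may assume $s_0<\bar u_0$. Then
  any position with $s(p)=s_0$ has $s^*=s_0$, and a slide from it does
  not change $s(p)$. Neither does a neutral step, nor, by Claim~1, an
  improvement. So $s(p)=s_0$ on the whole walk, which proves Claim~2.

  If $\bar u$ is not constant along the walk, then $t_0$ is in
  phase~3, where $\lambda(p)=\lambda(\hat p)$. The two claims give
  (T1), and there is nothing to show for (T2).

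  If $\bar u$ is constant, then the shadow walk has constant time by
  Claim~2. By (T2) for $\alpha$, the mask $a=\alpha(\hat p)$ is
  constant. The numbers $\max(\lambda_B(\hat p),R_j)$ never increase,
  by (T1), and the set $S\cap T(\hat p)$ never loses an element. So
  they are constant as well. If some position in phase~4 is protected
  via $Y$, then $T(\hat p)=T(Y)$, and therefore all positions are
  protected via $Y$. It follows that the value $v$ in
  (\ref{eq:shadow}) is the same for all positions at time $t_0$.
  Lemma~\ref{lem:plain} now applies to all blocks.
\end{proof}

\section{Monotone Tests}\label{sec:monotone}

The greedy tests need not be monotone. A natural monotone rule is to
reject $S$ when it has few elements in some member of the family. This
rule is expensive to evaluate when many members are close to their
thresholds. We avoid such near-ties by drawing the thresholds from a
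geometric distribution, a device known from low-diameter
decompositions of graphs~\cite{LS93,MPX13}.

\begin{lemma}[Monotone tests]\label{lem:monotone}
  Let $k,r,z$ be positive integers, let $\zeta:=32kr$, and suppose
  that $z>(k+1)\zeta$ and $|E|\leq N\leq4^r$. Every family $\Fam$ of
  at most $2^k$ subsets of $E$, each of size at least $z$, has a
  monotone $(z-(k+1)\zeta)$-test of depth at most $2N/r+8rz\zeta$,
  with a monotone probe of speed $6N/r+48r^2z^3\zeta$.
\end{lemma}

\begin{proof}
  By passing to subsets, we may assume that all members have size
  exactly $z$. Let $q:=2rz$. A \emph{chain} is a sequence of members,
  each of which has at least $\zeta$ elements outside of the union of
  its predecessors.

  \emph{The sample.} We claim that some $K\subseteq E$ with
  $|K|\leq2N/r$ has the following property: if the union $U$ of a
  chain has size at least $q$, then $|U\cap K|\geq z$. It suffices to
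  treat chains with $q\leq|U|<q+z$. They have length at most
  $3rz/\zeta=3z/(32k)$, so there are at most $2^{3z/32}$ such unions.
  Put each element into $K$ independently with probability $1/r$. By
  the Chernoff bound, a given union fails with probability at most
  $\exp(-z/4)$. So some union fails with probability less than $1/2$.
  By Markov's inequality, $K$ is too large with probability at most
  $1/2$. The claim follows, and we fix $K$.

  \emph{The rule.} A member $Z$ is a \emph{suspect} if
  $Z\cap K\cap S=\emptyset$. Given integers $0\leq G_Z\leq k+1$ for
  $Z\in\Fam$, we reject $S$ if and only if
  \[
  |K\setminus S|\geq z,\quad\text{or}\quad
  |Z\cap S|\leq\zeta G_Z\ \text{ for some suspect }Z.
  \]
  This rule is monotone. It rejects every set that is disjoint from a
  member, and every rejected set misses at least $z-(k+1)\zeta$
  elements. We evaluate it in three rounds.

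  In round~1, we ask $Q_1:=K$, and we stop if $|K\setminus S|\geq z$.

  In round~2, we know the suspects. Let $Q_2$ be the union of a
  maximal chain of suspects, chosen as a function of $S\cap K$. Since
  $Q_2\cap K\subseteq K\setminus S$, we have $|Q_2|<q$. By maximality,
  every suspect has fewer than $\zeta$ elements outside of $Q_2$. We
  ask $Q_2$ and compute $g_Z:=\lceil|Z\cap Q_2\cap S|/\zeta\rceil$ for
  each suspect. If $G_Z>g_Z$ for some suspect, then
  $|Z\cap S|\leq\zeta G_Z$, and we stop. Suspects with $G_Z<g_Z$
  satisfy $|Z\cap S|>\zeta G_Z$ and can be ignored.

  In round~3, we ask the union $Q_3$ of the sets $Z\setminus Q_2$ over
  the \emph{critical} suspects, those with $G_Z=g_Z$. This decides the
  rule. For rounds that are not reached, we set $Q_i:=\emptyset$.

  \emph{The thresholds.} Draw the $G_Z$ independently, with
  $\Pr[G_Z=i]=2^{-i-1}$ for $i\geq0$. With probability at least $3/4$,
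  they are all at most $k+1$. Fix the answers in the first two rounds,
  with $|K\setminus S|<z$. There are at most
  $4^{rz}\cdot2^q=2^{2q}$ possibilities. They do not depend on the
  $G_Z$, and they determine the suspects and the numbers $g_Z$.

  Condition on the set of suspects with $G_Z\geq g_Z$. Each of them
  satisfies $G_Z=g_Z$ with probability $1/2$, independently, and
  round~3 is reached only if they all do. So the probability of
  reaching round~3 with at least $3q$ critical suspects is at most
  $2^{-3q}$. By the union bound, we can fix numbers $G_Z\leq k+1$ such
  that $|Q_3|\leq3q\zeta$ for all inputs. The depth is then at most
  $2N/r+4q\zeta$, as claimed.

  \emph{The probe.} The sets $Q_2$ and $Q_3$ may change when $S$
  grows, and the reserves pay for these changes. Let
  \[
  x:=\min(z,|K\setminus S|),\qquad y:=qx+|Q_2\setminus S|\leq qz.
  \]
  When $S$ grows, either $x$ decreases, or both $x$ and $Q_2$ stay the
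  same. Similarly, as $|Q_2|<q$, either $y$ decreases, or both $y$ and
  $Q_3$ stay the same. Let $M_1,M_2,M_3$ be the indicator vectors of
  $Q_1,Q_2,Q_3$, with reserves $0$, $qx$ and $3q\zeta y$,
  respectively. Then $e(M_i(S),M_i(S'))=0$ whenever $S\subseteq S'$.
  Define
  \[
  \pi(S,u):=\clip{3u}M_1\ \vee\ \clip{3u-1}M_2\ \vee\ \clip{3u-2}M_3.
  \]
  This family is monotone by (\ref{eq:excess}), and it satisfies (P1).
  It satisfies (P2), because $M_i$ is determined by the rounds before
  round $i$, whose elements are flagged whenever $M_i$ has a positive
  coefficient. Its speed is at most
  $3\max_i e(0,M_i)\leq6N/r+12q^2z\zeta$, as claimed.
\end{proof}

\section{Counting Vertex Evaluations}\label{sec:counting}

\begin{theorem}[Lower bounds]\label{thm:main}
  The numbers of vertex evaluations that deterministic algorithms need
  in order to find the sink satisfy
  \begin{itemize}
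  \item[(i)] $\eval(n)\geq2^{\Omega(n^{1/10})}$ for USOs of the
    $n$-cube, and
  \item[(ii)] $\evala(n)\geq2^{\Omega(n^{1/32})}$ for acyclic USOs of
    the $n$-cube.
  \end{itemize}
\end{theorem}

\begin{proof}
  Given admissible parameters, run a deterministic algorithm for $2^k$
  queries against the adversary of level $k$ on $m$ blocks. By
  Theorems~\ref{thm:uso} and~\ref{thm:adversary}, all answers come
  from one USO of the $mL$-cube. On this USO, the algorithm makes the
  same queries, and by Lemma~\ref{lem:sink} none of them is the sink.
  So $\eval(mL)>2^k$. If all tests and probes are monotone, then
  $\evala(mL)>2^k$, by Lemma~\ref{lem:acyclic} and
  Theorem~\ref{thm:tame}. As both functions are nondecreasing, it
  remains to find such parameters for all large $k$, with
  $mL=O(k^{10})$ and $mL=O(k^{32})$, respectively.

  For (i), let $\zeta:=300k^3$ and $\eta:=5k^2$, and choose
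  \begin{align*}
  z_j&:=(k+1-j)\zeta,& w&:=3k\zeta,& L&:=\zeta^2,\\
  b_j&:=(k+1-j)\eta,& h&:=3k\eta,& m&:=\eta^2.
  \end{align*}
  Then $z_0\leq w$, $L=100k^2w$, and $b_0+kh=(3k^2+k+1)\eta\leq m$.
  Lemma~\ref{lem:greedy} provides the tests and probes, because
  $z_0+kL/\zeta\leq w$ and $b_0+km/\eta\leq h$. We have $L=O(k^6)$ and
  $m=O(k^4)$.

  For (ii), let $r:=1200k^2$, $\zeta:=32kr$, $r':=8k$ and
  $\eta:=32kr'$, and choose
  \begin{align*}
  z_j&:=(k+1-j)(k+1)\zeta,& w&:=96r^2z_0^3\zeta,& L&:=100k^2w,\\
  b_j&:=(k+1-j)(k+1)\eta,& h&:=16r'b_0\eta,& m&:=2kh.
  \end{align*}
  Again $z_0\leq w$ and $b_0+kh\leq m$. We have $z_0=O(k^5)$,
  $w=O(k^{22})$ and $L=O(k^{24})$, as well as $b_0=O(k^4)$, $h=O(k^7)$
  and $m=O(k^8)$. So $L\leq4^r$ and $m\leq4^{r'}$ for large $k$. Since
  $6L/r=w/2$ and $2m/r'=h/2$, Lemma~\ref{lem:monotone} provides the
  required monotone tests and probes.
\end{proof}

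The bounds carry over to the total search problem of finding either a
sink or a violation of the USO property~\cite{FGMS20}, since on a USO
the sink is the only solution. They also apply to algorithms with
little randomness. Suppose that an algorithm uses $d$ random bits and,
on every acyclic USO, evaluates the sink within $M$ queries with
positive probability. Trying all choices of the bits shows that
$2^dM\geq\evala(n)$.

\section{Conclusion}\label{sec:conclusion}

We have shown that no deterministic algorithm finds the sink of a USO
with polynomially or quasi-polynomially many evaluations, even if the
USO is acyclic. The proof embeds USOs into schemes, where an
orientation can be erased in most of the cube and kept at prescribed
vertices.

We have not tried to optimize the exponents $1/10$ and $1/32$. For
general USOs, the natural question is whether $\log\eval(n)$ is linear
in $n$. Our division into blocks, each much larger than the depth of
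its test, seems too wasteful to decide this.

The tests are chosen after the queries of the algorithm are known. The
proof therefore gives no bound for algorithms with unrestricted
randomness, and we leave open whether they also need $2^{n^{\Omega(1)}}$
evaluations. Nor do we claim that our orientations arise from actual
linear programs or complementarity problems.

Finally, Bosshard and G\"artner suggest that border USOs and odd USOs
may be easier to solve than general ones~\cite{BG17}. Our construction
does not preserve the parity conditions that define these classes. A
deterministic polynomial algorithm for either of them would now prove
a superpolynomial separation from general USOs.

\end{document}
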